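\documentclass{amsart}

\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}

\numberwithin{equation}{section}

\providecommand{\rad}{\mathop{\rm rad}\nolimits}
\renewcommand{\mod}{\mathop{\rm mod}\nolimits}
\providecommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Img}{\operatorname{Im}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[COMPOSITION FACTORS ALONG ORBITS AND RESOLUTIONS]{COMPOSITION FACTORS ALONG AUSLANDER-REITEN ORBITS AND MINIMAL RESOLUTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lengths of the Auslander-Reiten translates of a module over a self-injective artin algebra, and the lengths of the syzygies of a module over any artin algebra, either tend to infinity or stay bounded. In the bounded case the composition factors are periodic outside a set of density zero. The same alternative holds for Betti numbers over every commutative noetherian local ring, which settles the unbounded case of a question of Ramras.
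\end{abstract}

\maketitle

\section{Introduction and main results}

Throughout, $A$ is an artin algebra and $\mod A$ is the category of its finitely generated right modules. For $M$ in $\mod A$, we write $\ell(M)$ for the composition length of $M$ and $[M]$ for its class in the Grothendieck group $K_0(A)$. The simple modules form a basis of $K_0(A)$, so $[M]$ is a vector in $\NN^s$, where $\NN=\{0,1,2,\ldots\}$ and $s$ is the number of simple modules. Such vectors are compared coordinatewise. We use $\tau=D\Tr$ for the Auslander-Reiten translation, $\Omega M$ for the kernel of a projective cover of $M$, and $\Gamma_A$ for the Auslander-Reiten quiver of $A$.

An indecomposable module which lies on no short cycle is determined by its composition factors \cite{AR}, \cite{RSS}. A.~Jaworska, P.~Malicki and A.~Skowro\'nski \cite{JMS} proved an analogue for components of $\Gamma_A$, and showed that it fails without their hypothesis on short cycles, already for symmetric algebras. It is now known that every representation-infinite artin algebra has two non-isomorphic indecomposable modules with the same composition factors \cite{CCWX}, \cite{LZ}. One would therefore like to know how such coincidences are distributed in $\Gamma_A$.

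C.~M.~Ringel \cite{Ri} asked whether a component of $\Gamma_A$ contains only finitely many modules with given composition factors, or equivalently of given length. The answer is positive for tame algebras over algebraically closed fields \cite{CB}, for wild hereditary algebras \cite{Z}, and for regular components of several shapes, among them $\mathbb{ZA}_\infty^\infty$ and $\mathbb{ZD}_\infty$ \cite{MR}. It is negative in general: S.~Liu and R.~Schulz \cite{LS} found a symmetric algebra with an infinite $\tau$-orbit of modules of constant length. Their example leaves open whether an orbit can return infinitely often to the same composition factors while making higher and higher excursions between the returns.

For a self-injective algebra this is a question on minimal projective resolutions, and in that form it has a long history in commutative algebra. M.~Ramras \cite{Ra} asked whether the Betti numbers of a finitely generated module over a commutative noetherian local ring are either eventually constant or tend to infinity; see \cite[Section 4.3]{Av} for this and related problems. Positive answers are known for special classes of rings, such as complete intersections \cite{E}, \cite{Av}, rings with radical cube zero \cite{Les}, and artin rings of small length \cite{GP}. As far as we know, even for commutative artin rings it has been open whether a Betti sequence with a bounded subsequence must be bounded.

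The purpose of this article is to show that such excursions never occur, and to describe the bounded sequences.

We need two notions. A subset $E$ of $\NN$ has \emph{density zero} if
\[\lim_{n\to\infty}\frac1n\max_{m\in\NN}\#\big(E\cap[m,m+n)\big)=0,\]
that is, if its Banach density is zero. We call a sequence $(a_n)_{n\geq0}$ in $\NN^s$ \emph{nearly periodic} if it is bounded and there is a periodic sequence $(p_n)_{n\geq 0}$ in $\NN^s$ such that $a_n\geq p_n$ for all large $n$, and $a_n=p_n$ for all $n$ outside a set of density zero.

Our first theorem concerns the orbits in $\Gamma_A$.

\begin{theorem}\label{thm1}
Let $A$ be a self-injective artin algebra.
\begin{itemize}
\item[(a)] For every $d\geq1$ there is an integer $b$, depending only on $A$ and $d$, with the following property. If $M$ is an indecomposable non-projective module, $m\leq j\leq n$ are integers, and $\tau^mM$ and $\tau^nM$ have length at most $d$, then $\ell(\tau^jM)\leq b$.
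\item[(b)] For every indecomposable non-projective module $M$, either $\ell(\tau^nM)$ tends to infinity as $n\to\infty$, or the sequence $([\tau^nM])_{n\geq0}$ is nearly periodic. The same holds with $\tau^{-1}$ in place of $\tau$.
\end{itemize}
\end{theorem}

Thus the phenomenon discovered by Liu and Schulz is the only reason for an orbit to contain infinitely many modules with the same composition factors.

\begin{corollary}
Let $A$ be a self-injective artin algebra.
\begin{itemize}
\item[(a)] The $\tau$-orbit of an indecomposable non-projective module $M$ contains infinitely many modules with the same composition factors if and only if it is infinite and one of the sequences $(\ell(\tau^nM))_{n\geq0}$ and $(\ell(\tau^{-n}M))_{n\geq0}$ is bounded.
\item[(b)] A component of $\Gamma_A$ of the form $\mathbb{ZA}_\infty$ contains infinitely many modules with the same composition factors if and only if the orbit forming its mouth satisfies the conditions in {\rm(a)}.
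\end{itemize}
\end{corollary}

By a theorem of E.~L.~Green and D.~Zacharia \cite{GZ} and its dual, every regular component containing an orbit as in (a) is of the form $\mathbb{ZA}_\infty$.

Theorem \ref{thm1} is deduced from the second main result, which needs no assumption on the algebra.

\begin{theorem}\label{thm2}
Let $A$ be an artin algebra.
\begin{itemize}
\item[(a)] For every $d\geq 1$ there is an integer $b$, depending only on $A$ and $d$, with the following property. If $M$ is in $\mod A$, $0\leq m\leq j\leq n$, and $\Omega^mM$ and $\Omega^nM$ have length at most $d$, then $\ell(\Omega^jM)\leq b$.
\item[(b)] For every $M$ in $\mod A$, either $\ell(\Omega^nM)$ tends to infinity, or the sequence $([\Omega^nM])_{n\geq0}$ is nearly periodic.
\end{itemize}
\end{theorem}

The method also reaches rings of positive dimension. Let $R$ be a commutative noetherian local ring, and let $\Lambda$ be an $R$-algebra which is finitely generated as an $R$-module. The $n$th \emph{Betti number} $\beta_n(M)$ of a finitely generated right $\Lambda$-module $M$ is the length over $R$ of $\Tor_n^\Lambda(M,\Lambda/\rad\Lambda)$. For $\Lambda=R$, it is the rank of the $n$th term of the minimal free resolution of $M$.

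\begin{theorem}\label{thm3}
Let $R$ and $\Lambda$ be as above, and let $g$ be the minimal number of generators of the maximal ideal of $R$.
\begin{itemize}
\item[(a)] For every $d\geq1$ there is an integer $b$, depending only on $R$, $\Lambda$ and $d$, with the following property. If $M$ is a finitely generated $\Lambda$-module, $g\leq m\leq j\leq n$, and $\beta_m(M),\beta_n(M)\leq d$, then $\beta_j(M)\leq b$.
\item[(b)] For every finitely generated $\Lambda$-module $M$, the sequence $(\beta_n(M))_{n\geq0}$ either tends to infinity or is nearly periodic.
\end{itemize}
\end{theorem}

In particular, \emph{over any commutative noetherian local ring, every unbounded Betti sequence tends to infinity}. This reduces the question of Ramras to bounded sequences. For these we obtain near periodicity, but we do not prove that they are eventually constant. The examples in Section \ref{s4} show that, for non-commutative algebras, the exceptional set of density zero can be infinite, and the convergence to infinity can be as slow as $\log n$.

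The proofs rest on the semicontinuity of Betti numbers and on the noetherian property of spaces of modules. These two facts were used to bound finite homological dimensions in terms of the vector space dimension (see \cite{JL}, \cite{Sch}). There one looks at the first time a Betti number vanishes; here we look at the first time a syzygy becomes small again. Near periodicity then follows from a theorem of J.~P.~Bell, D.~Ghioca and T.~J.~Tucker \cite{BGT}. For Theorem \ref{thm3} we also use the finite length model of the Koszul complex due to J.-P.~Serre (see \cite[Section 4.1]{Av}).

Unexplained terminology can be found in \cite{ARS} for artin algebras, in \cite{Av} for differential graded algebras, and in \cite{Ma}, \cite{Se} for complete local rings and Witt vectors.

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}\label{s2}

For $x\in\NN^s$, let $\|x\|$ be the sum of the coordinates of $x$. Recall that subspaces, quotients and finite disjoint unions of noetherian topological spaces are noetherian, and that a topology coarser than a noetherian one is noetherian. In a noetherian space, every union of open sets is the union of finitely many of them. We will apply the main theorem of \cite{BGT}, which reads as follows.

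\smallskip
\textit{Let $X$ be a noetherian space, $\sigma\colon X\to X$ a continuous map, $Y$ a closed subset of $X$, and $x\in X$. Then $\{n\in\NN\mid\sigma^n(x)\in Y\}$ is the union of finitely many arithmetic progressions and a set of density zero.}
\smallskip

Let $\mathscr S$ be a set of sequences $a=(a_n)_{n\geq0}$ in $\NN^s$, and put $\mathscr S_d=\{a\in\mathscr S\mid\|a_0\|\leq d\}$. We call $\mathscr S$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(i)] $\mathscr S$ is closed under the shift $\sigma(a_0,a_1,\ldots)=(a_1,a_2,\ldots)$.
\item[(ii)] There is $c\geq1$ such that $\|a_1\|\leq c\|a_0\|$ for all $a\in\mathscr S$.
\item[(iii)] For every $d\geq 1$, there is a noetherian topology on $\mathscr S_d$ in which all sets $Z(n,y)=\{a\in\mathscr S_d\mid a_n\geq y\}$, for $n\in\NN$ and $y\in\NN^s$, are closed.
\end{itemize}
The first two steps show that the conclusions of our theorems hold for any admissible set. The remaining steps show that syzygies give an admissible set.\\

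\noindent (1) \emph{Let $\mathscr S$ be admissible and $d\geq1$. There is an integer $b$ such that $\|a_j\|\leq b$ whenever $a\in\mathscr S$, $m\leq j\leq n$, and $\|a_m\|,\|a_n\|\leq d$.}

For $h\geq1$, consider the set
\[O_h=\{a\in\mathscr S_d\mid \|a_h\|\leq d\}.\]
Its complement is the union of the finitely many sets $Z(h,y)$ with $\|y\|=d+1$, so $O_h$ is open. Since $\mathscr S_d$ is noetherian, there is $r\geq1$ such that
\[\bigcup_{h\geq1}O_h=O_1\cup\dots\cup O_r.\]
We claim that $b=c^rd$ has the required property. Let $a,m,j,n$ be as in the statement. We may assume that $\|a_j\|>d$, so that $m<j<n$. Let $i$ be the largest index with $i<j$ and $\|a_i\|\leq d$. Then $\sigma^i(a)$ belongs to $O_{n-i}$, and hence to $O_h$ for some $h$ with $1\leq h\leq r$. Thus $\|a_{i+h}\|\leq d$, and the choice of $i$ forces $i+h>j$. Therefore $j-i<r$, and conditions (i) and (ii) give $\|a_j\|\leq c^{j-i}\|a_i\|\leq b$.\\

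\noindent (2) \emph{Let $\mathscr S$ be admissible and $a\in\mathscr S$. Then either $\|a_n\|$ tends to infinity or $a$ is nearly periodic.}

Suppose that $\|a_n\|$ does not tend to infinity. Then $a$ has a bounded subsequence, so $a$ is bounded by (1), say $\|a_n\|\leq d$ for all $n$. Hence $X=\{\sigma^n(a)\mid n\in\NN\}$ is contained in $\mathscr S_d$. Give $X$ the coarsest topology in which all sets $X\cap Z(n,y)$ are closed. This topology is noetherian by (iii). The map $\sigma\colon X\to X$ is continuous, because the preimage of $X\cap Z(n,y)$ is $X\cap Z(n+1,y)$.

For $1\leq i\leq s$ and $0\leq v\leq d+1$, let $E(i,v)$ be the set of all $n$ such that the $i$th coordinate of $a_n$ is at least $v$. By \cite{BGT}, each $E(i,v)$ is the union of finitely many infinite arithmetic progressions and a set of density zero. Let $q$ be a common multiple of the differences of all these progressions. For each residue class modulo $q$, the set $E(i,v)$ either contains all large members of the class, or meets the class in a set of density zero. The first case occurs for $v=0$, and the second for $v=d+1$.

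Define the $i$th coordinate of $p_n$ to be the largest $v$ such that $E(i,v)$ contains all large members of the class of $n$. Then $(p_n)$ is periodic and $a_n\geq p_n$ for all large $n$. If the $i$th coordinate of $a_n$ exceeds this value $v$, then $n\in E(i,v+1)$, and this set meets the class of $n$ in a set of density zero. Hence $a_n=p_n$ outside a set of density zero.\\

\noindent (3) In the rest of the article, $C$ denotes either a field or a complete discrete valuation ring whose maximal ideal is generated by a prime number $p$. By Cohen's structure theorem \cite[\S\S 28, 29]{Ma}, every complete noetherian local ring $R$ admits a local homomorphism $C\to R$, for some such $C$, which is an isomorphism on residue fields. An $R$-module of finite length has then the same length over $C$, and we denote this length by $|-|$. Up to isomorphism, there are only finitely many $C$-modules of a given length.

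Let $L$ be a $C$-module of finite length. A \emph{rank function} on $L$ is a function of the form $\rho(x)=|\Img\varphi(x)|$, where $U$ and $U'$ are $C$-modules of finite length and $\varphi\colon L\to\Hom_C(U,U')$ is $C$-linear. We prove the following statement.

\emph{There is a noetherian topology on $L$ in which $\{x\in L\mid\rho(x)\leq v\}$ is closed for every rank function $\rho$ and every integer $v$.}

If $C$ is a field, we take the Zariski topology; the sets in question are defined by the vanishing of minors.

Otherwise we use Witt coordinates, as in the Greenberg transform. Let $k$ be an algebraic closure of the residue field of $C$, and $W$ the ring of Witt vectors over $k$. There is a local homomorphism $C\to W$ \cite[\S 29]{Ma}. Since $p$ generates the maximal ideals of both rings, the functor $-\otimes_CW$ is exact and preserves lengths. So every rank function on $L$ is the pull-back of a rank function on $L\otimes_CW$, and we may assume that $C=W$.

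Choose generators $x_1,\ldots,x_m$ of $L$ and an integer $e\geq1$ with $p^eL=0$. Let $Y$ be the set of all $m$-tuples of Witt vectors in which only the first $e$ components may be non-zero. This is an affine space $k^{me}$. As $k$ is perfect, the map
\[\pi\colon Y\to L,\qquad \pi(y_1,\ldots,y_m)=y_1x_1+\dots+y_mx_m,\]
is surjective. We give $L$ the quotient of the Zariski topology on $Y$.

Let $\rho$ be the rank function attached to $\varphi\colon L\to\Hom_W(U,U')$. Write $U'$ as the cokernel of a matrix $G$ over $W$ with $h\geq 1$ rows, choose generators of $U$, and lift each $\varphi(x_i)$ to a matrix $G_i$ over $W$ with $h$ rows. The cokernel of $\varphi(\pi(y))$ is the cokernel of the block matrix
\[\big(\,G\mid y_1G_1+\dots+y_mG_m\,\big).\]
Its length is the least valuation of an $h\times h$ minor of this matrix. Thus $\rho(\pi(y))\leq v$ if and only if all these minors have valuation at least $|U'|-v$, that is, if and only if their first $|U'|-v$ Witt components vanish. Each Witt component of a minor is a polynomial over $k$ in the coordinates of $y$. Hence this condition is Zariski closed, as required.

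We note a consequence. Let $\rho_1,\ldots,\rho_m$ be rank functions on $L$, and let $f$ be a real function of $m$ variables which is non-increasing in each variable. Then, for every real number $v$,
\begin{equation}\label{closed}
\{x\in L\mid f(\rho_1(x),\ldots,\rho_m(x))\geq v\}\quad\text{is closed in }L.
\end{equation}
Indeed, each $\rho_i$ takes only finitely many values, so this set is a finite union of sets of the form $\{x\mid\rho_1(x)\leq v_1,\ldots,\rho_m(x)\leq v_m\}$.\\

\noindent (4) \emph{Let $A$ be a connected artin algebra. The set $\mathscr S$ of all sequences $([\Omega^nM])_{n\geq0}$, for $M$ in $\mod A$, is admissible.}

Condition (i) is clear, and (ii) holds with $c=\ell(A)$. To prove (iii), fix $d\geq1$. Since $A$ is connected, its centre is a local artin ring, and we regard $A$ as a $C$-algebra of finite length, with $C$ as in (3).

The $A$-modules $M$ with $\ell(M)\leq d$ have bounded length over $C$. So there are only finitely many possibilities for the pair $(U,z)$, where $U$ is the underlying $C$-module of $M$, taken up to isomorphism, and $z=[M]$. An $A$-module structure on $U$ is an element $x$ of the $C$-module of finite length
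\[L_U=\Hom_C(A,\End_C(U)),\]
and we denote the corresponding $A$-module by $M_x$. Let $X(U,z)$ be the set of module structures $x\in L_U$ with $[M_x]=z$, with the topology induced by the one constructed in (3). The disjoint union $X$ of these finitely many spaces is noetherian, and $x\mapsto([\Omega^nM_x])_{n\geq0}$ maps $X$ onto $\mathscr S_d$. We give $\mathscr S_d$ the quotient topology. It remains to prove that, for all $n$ and $y$, the set
\begin{equation}\label{upper}
\{x\in X(U,z)\mid[\Omega^nM_x]\geq y\}
\end{equation}
is closed in $X(U,z)$.

Let $P_1,\ldots,P_s$ be the indecomposable projective right $A$-modules. Let $T_i$ be the simple left $A$-module with $P_i\otimes_AT_i\neq0$, and put $t_i=|P_i\otimes_AT_i|$. For each $i$, fix a free resolution
\[\cdots\longrightarrow A^{q_{i2}}\longrightarrow A^{q_{i1}}\longrightarrow A^{q_{i0}}\longrightarrow T_i\longrightarrow0.\]
Tensoring it with $M_x$ gives a complex with terms $U^{q_{ij}}$. Its differentials are matrices whose entries are the values of $x$ at fixed elements of $A$, so they depend $C$-linearly on $x$. Hence the length $\rho_{ij}(x)$ of the image of the differential $U^{q_{ij}}\to U^{q_{i,j-1}}$ is a rank function on $L_U$. We put $\rho_{i0}=0$.

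Let $F$ be the minimal projective resolution of $M_x$, and let $m_{ij}$ be the multiplicity of $P_i$ in $F_j$. Computing $\Tor^A_j(M_x,T_i)$ in two ways, we obtain
\[t_im_{ij}=q_{ij}|U|-\rho_{ij}(x)-\rho_{i,j+1}(x).\]
On the other hand,
\[[\Omega^nM_x]=(-1)^nz+\sum_{j=0}^{n-1}(-1)^{n-1-j}[F_j].\]
After substituting the first formula in the second, the terms $\rho_{ij}(x)$ with $j<n$ cancel. With $\gamma_{in}=\sum_{j=0}^{n-1}(-1)^{n-1-j}q_{ij}$, the result is
\[[\Omega^nM_x]=(-1)^nz+\sum_{i=1}^s\frac{\gamma_{in}|U|-\rho_{in}(x)}{t_i}\,[P_i].\]
The vectors $[P_i]$ have non-negative coordinates. So every coordinate of $[\Omega^nM_x]$ is a non-increasing function of $\rho_{1n}(x),\ldots,\rho_{sn}(x)$, and the set \eqref{upper} is closed by \eqref{closed}.\\

\noindent (5) \emph{Theorem \ref{thm2} holds.} For a connected algebra, it follows from (1), (2) and (4), because $\|[M]\|=\ell(M)$. In general, decompose $A$ into a product of connected algebras, and decompose $M$ accordingly. For (a), we add the bounds obtained for the factors. For (b), if $\ell(\Omega^nM)$ does not tend to infinity, then the same is true for each of the summands of $M$. Each of them gives a nearly periodic sequence, and so $([\Omega^nM])$ is nearly periodic.\\

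\noindent (6) \emph{Theorem \ref{thm1} holds.} Let $A$ be self-injective. The Nakayama functor $\nu$ is an exact self-equivalence of $\mod A$. Hence it commutes with $\Omega$ up to isomorphism, and acts on $K_0(A)$ by a permutation $\theta$ of the coordinates. For an indecomposable non-projective module $M$ we have $\tau M\cong\nu\Omega^2M$ \cite[Section IV.3]{ARS}, and $\tau M$ is again indecomposable and non-projective. Therefore
\[[\tau^nM]=\theta^n[\Omega^{2n}M]\quad\text{and}\quad\ell(\tau^nM)=\ell(\Omega^{2n}M)\qquad\text{for } n\geq0.\]
Part (a) follows by applying Theorem \ref{thm2}(a) to the module $\tau^mM$ and the indices $0\leq2(j-m)\leq2(n-m)$.

If $\ell(\tau^nM)$ does not tend to infinity, then neither does $\ell(\Omega^nM)$. By Theorem \ref{thm2}(b), the sequence $([\Omega^nM])$ is nearly periodic; let $(p_n)$ be a periodic sequence as in the definition. The periodic sequence $(\theta^np_{2n})$ then shows that $([\tau^nM])$ is nearly periodic. The statement for $\tau^{-1}$ is obtained by applying this to the $A^{\op}$-module $DM$.\\

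\noindent (7) \emph{The Corollary holds.} Suppose that the orbit of $M$ contains infinitely many modules with the same composition factors. Then the orbit is infinite, and one of the sequences $(\ell(\tau^nM))$ and $(\ell(\tau^{-n}M))$ does not tend to infinity. That sequence is bounded by Theorem \ref{thm1}(b). The converse holds because only finitely many vectors $[N]$ correspond to modules $N$ of bounded length. This proves (a).

In a component of the form $\mathbb{ZA}_\infty$, every module is the $j$th term of the ray starting at a unique module $N$ on the mouth. The maps along this ray are proper monomorphisms, so a module of length at most $d$ has $j\leq d$ and $\ell(N)\leq d$. Hence the component contains infinitely many modules of bounded length if and only if its mouth does. This proves (b).

\section{Proof of Theorem \ref{thm3}}\label{s3}

Let $\mm$ be the maximal ideal of $R$, and put $T=\Lambda/\rad\Lambda$. Since $\mm\Lambda\subseteq\rad\Lambda$, completion at $\mm$ changes neither $T$ nor $g$ nor the Betti numbers. So we assume that $R$ is complete, and we choose $C\to R$ as in step (3) of Section \ref{s2}. Every finitely generated $\Lambda$-module $M$ now has a minimal projective resolution $F$. The complex $F\otimes_\Lambda T$ has zero differential, and $\beta_n(M)=|F_n\otimes_\Lambda T|$. In particular, $F_n$ is a quotient of $\Lambda^{\beta_n(M)}$.

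By steps (1) and (2) of Section \ref{s2}, it suffices to prove that the set
\[\mathscr S=\{(\beta_{g+n}(M))_{n\geq0}\mid M\text{ is a finitely generated $\Lambda$-module}\}\]
of sequences in $\NN$ is admissible. Condition (i) follows by replacing $M$ with $\Omega M$. The modules with a bounded number of generators no longer have bounded length, so for (iii) we will replace them by differential graded (DG) modules of bounded length.\\

\noindent (1) \emph{The Koszul complex has a model of finite length.} This is the construction of Serre. Let $\mathcal K$ be the DG algebra obtained by tensoring $\Lambda$ with the Koszul complex of $R$ on $g$ generators of $\mm$. It is concentrated in degrees $0,\ldots,g$. For $u>g$,
\[J^u=\bigoplus_{i=0}^g\mm^{u-i}\mathcal K_i\]
is a two-sided DG ideal of $\mathcal K$. The complex $J^u/J^{u+1}$ is the homogeneous part of degree $u$ of the Koszul complex of $\bigoplus_i\mm^i\Lambda/\mm^{i+1}\Lambda$, a finitely generated graded module over a polynomial ring in $g$ variables over $R/\mm$. This Koszul complex has homology of finite length, so $J^u/J^{u+1}$ is acyclic for all large $u$. By completeness, $J^u$ is the inverse limit of the complexes $J^u/J^v$ along surjective maps, and hence $J^u$ is acyclic for all large $u$.

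Fix such a $u$ and put $B=\mathcal K/J^u$. Then $B$ is a DG algebra of finite length, $B_0=\Lambda/\mm^u\Lambda$, and $\mathcal K\to B$ is a quasi-isomorphism. The map $B\to H_0(B)=\Lambda/\mm\Lambda\to T$ makes $T$ a left DG $B$-module.

If $F$ is a projective resolution of a $\Lambda$-module $M$, we have quasi-isomorphisms
\[F\otimes_\Lambda B\longleftarrow F\otimes_\Lambda\mathcal K\longrightarrow M\otimes_\Lambda\mathcal K.\]
Consequently,
\begin{equation}\label{vanish}
H_i(F\otimes_\Lambda B)=0\qquad\text{for }i>g.
\end{equation}
\smallskip

\noindent (2) \emph{Put $c=|B_0|$. Then $\beta_i(M)\leq c\,\beta_{i-1}(M)$ for all $M$ and all $i>g$. In particular, $\mathscr S$ satisfies {\rm(ii)}.} For $\Lambda=R$, an estimate of this kind also follows from the uniform Artin-Rees theorem of \cite{AHS}.

Let $(F,\partial)$ be the minimal projective resolution of $M$, and let $z\in F_i$ be an element with $\partial z\in\mm^uF_{i-1}$. Then $z\otimes1$ is a cycle of degree $i$ in $F\otimes_\Lambda B$, and hence a boundary by \eqref{vanish}. Its image in $F\otimes_\Lambda T$ is a boundary as well, so it is zero. This shows that the kernel of the map $F_i\to F_{i-1}/\mm^uF_{i-1}$ induced by $\partial$ lies in the kernel of $F_i\to F_i\otimes_\Lambda T$. Therefore
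\[\beta_i(M)\leq|F_{i-1}/\mm^uF_{i-1}|\leq c\,\beta_{i-1}(M).\]
\smallskip

\noindent (3) Fix a semifree resolution $Q\to T$ of the left DG $B$-module $T$, having a basis $\mathcal E$ concentrated in non-negative degrees and finite in each degree. It is obtained by successively killing cycles; finiteness holds because $B$ has finite length. We prove the following statement.

\emph{For every $d\geq1$ there is an integer $d'$ with the following property. For each $a\in\mathscr S_d$ there is a right DG $B$-module $V$, concentrated in degrees $0,\ldots,g$, such that $|V|\leq d'$ and $a_n=|H_n(V\otimes_BQ)|$ for all $n\geq0$.}

Write $a_n=\beta_{g+n}(M)$, and let $F$ be the minimal projective resolution of $\Omega^gM$. Then $a_n=|F_n\otimes_\Lambda T|$, and $a_n\leq c^nd$ by (2). Consider the right DG $B$-module $Y=F\otimes_\Lambda B$. Since $B$ is non-negatively graded,
\[Y'=\partial Y_{g+1}\oplus\bigoplus_{i>g}Y_i\]
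is a DG submodule of $Y$, and it is acyclic by \eqref{vanish}. Put $V=Y/Y'$. As a graded $C$-module, $V$ is a quotient of $(F_0\oplus\dots\oplus F_g)\otimes_\Lambda B$. Hence
\[|V|\leq|B|\,(a_0+\dots+a_g)\leq|B|\,d\,(1+c+\dots+c^g),\]
and we take the right hand side for $d'$. Finally, there are quasi-isomorphisms
\[V\otimes_BQ\longleftarrow Y\otimes_BQ=F\otimes_\Lambda Q\longrightarrow F\otimes_\Lambda T.\]
The first is a quasi-isomorphism because $Q$ is semifree, and the second because $F$ is a complex of projective modules in non-negative degrees. The last complex has zero differential, so $|H_n(V\otimes_BQ)|=a_n$.\\

\noindent (4) \emph{The set $\mathscr S$ satisfies {\rm(iii)}.} Fix $d\geq1$, and let $d'$ be as in (3). Up to isomorphism, there are only finitely many graded $C$-modules $U$ which are concentrated in degrees $0,\ldots,g$ and have length at most $d'$. For each of them, let $L_U$ be the $C$-module of all pairs $x=(\delta,\mu)$, where $\delta\colon U\to U$ is $C$-linear of degree $-1$, and $\mu\colon U\otimes_CB\to U$ is $C$-linear of degree $0$. Then $L_U$ has finite length. A right DG $B$-module structure on $U$ is an element $x$ of $L_U$, and we denote the resulting DG module by $V_x$.

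The graded $C$-module underlying $V_x\otimes_BQ$ is $\bigoplus_{e\in\mathcal E}U\otimes e$. It does not depend on $x$, and its part of degree $n$ has a finite length $l_n$. If $\partial e=\sum_{e'}b_{ee'}e'$ with $b_{ee'}\in B$, then the differential of $V_x\otimes_BQ$ is given by
\[w\otimes e\longmapsto\delta(w)\otimes e+(-1)^{\deg w}\sum_{e'}\mu(w\otimes b_{ee'})\otimes e'.\]
This expression is $C$-linear in $x$. Hence the length $\rho_n(x)$ of the image of the differential starting in degree $n$ is a rank function on $L_U$, and
\[|H_n(V_x\otimes_BQ)|=l_n-\rho_n(x)-\rho_{n+1}(x).\]

Let $X(U)$ be the subspace of $L_U$ formed by the DG module structures $x$ for which the sequence $(|H_n(V_x\otimes_BQ)|)_{n\geq0}$ belongs to $\mathscr S_d$. The disjoint union of the finitely many spaces $X(U)$ is noetherian, and it maps onto $\mathscr S_d$ by (3). By \eqref{closed}, the preimage of each set $Z(n,y)$ is closed. So the quotient topology on $\mathscr S_d$ satisfies (iii).

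Thus $\mathscr S$ is admissible, and Theorem \ref{thm3} follows.

\section{Examples}\label{s4}

All the cases allowed by Theorem \ref{thm1}(b) occur. A non-periodic module over a symmetric algebra may have translates of constant length in both directions \cite{LS}. For the trivial module of the Klein four group in characteristic two, the lengths tend to infinity in both directions. The commutative Gorenstein artin ring constructed by D.~A.~Jorgensen and L.~M.~\c{S}ega \cite{JS} has an orbit whose lengths are bounded in one direction and grow exponentially in the other. Moreover, the periodic sequence $(p_n)$ need not be constant: for the trivial module of the quaternion group of order $8$ in characteristic two, the translates have lengths $1,9,1,9,\ldots$.

We now show that neither alternative in Theorem \ref{thm2}(b) can be sharpened in the obvious way. The construction combines a quantum exterior algebra, as in \cite{LS}, with the linear recurrence of C.~Lech \cite{Le}.

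Let $p$ be a prime number, $K=\mathbb F_p(t)$, and $(\lambda_1,\lambda_2,\lambda_3)=(1+t,t,1)$. Let $E$ be the $K$-algebra with generators $x_1,x_2,x_3$ and relations
\[x_i^2=0,\qquad\lambda_jx_ix_j+\lambda_ix_jx_i=0\quad(i<j).\]
It has dimension $8$, with a basis formed by the ordered square-free monomials. For $n\geq0$, put
\[u_n=\lambda_1^nx_1+\lambda_2^nx_2+\lambda_3^nx_3.\]
The relations give $u_nu_{n+1}=0$, and so $\dim u_nE+\dim u_{n+1}E\leq8$. The elements $u_n$, $u_nx_2$, $u_nx_3$, $u_nx_2x_3$ are linearly independent. Hence $\dim u_nE=4$ for all $n$, and the kernel of left multiplication by $u_n$ on $E$ is $u_{n+1}E$.

Let $Y$ be the left $E$-module with basis $y,y'$ and action
\[x_1y=y',\qquad x_2y=x_3y=-y',\qquad x_iy'=0.\]
Then $u_ny=((1+t)^n-t^n-1)y'$, which vanishes if and only if $n\in\{1,p,p^2,\ldots\}$. Put $z_n=1$ for these $n$, and $z_n=0$ for all other $n\geq0$.

Let $H$ be either $K$ or $K[\varepsilon]/(\varepsilon^2)$. We regard $Y$ as an $E$-$H$-bimodule annihilated by $\rad H$, and consider the triangular matrix algebra
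\[A=\begin{pmatrix}E&Y\\0&H\end{pmatrix}.\]
Its first row $P=E\oplus Y$ is an indecomposable projective module. We list the top of $P$ as the first simple module, and denote the second one by $S$. Every subspace of $Y$ is a submodule of $P$ isomorphic to a direct sum of copies of $S$.

Consider the modules $M_n=u_nP=u_nE\oplus u_nY$. We have $[M_n]=(4,1-z_n)$. Left multiplication by $u_n$ is a projective cover $P\to M_n$. Its kernel is the sum of $u_{n+1}E$ and a subspace of $Y$ of dimension $1+z_n$, which contains the subspace $u_{n+1}Y$ of dimension $1-z_{n+1}$. Choosing a vector space complement, we obtain
\[\Omega M_n\cong M_{n+1}\oplus S^{\,z_n+z_{n+1}}.\]

Assume first that $H=K$. Then $S$ is projective, and so
\[[\Omega^nM_0]=(4,\,1+z_{n-1})\qquad\text{for }n\geq1.\]
This sequence equals $(4,1)$ except at the places $n=p^i+1$, where it equals $(4,2)$. It is nearly periodic but not eventually periodic.

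Assume now that $H=K[\varepsilon]/(\varepsilon^2)$. Then $\Omega S\cong S$, so the copies of $S$ accumulate, and
\[\ell(\Omega^nM_0)=5+2\,\#\{i\geq0\mid p^i<n\}.\]
These lengths tend to infinity like $2\log_pn$. In particular, no positive power of $n$ is a general lower bound in the first alternative of Theorem \ref{thm2}(b).

We close with three questions which our arguments do not answer. First, does Theorem \ref{thm1} hold for the infinite $\tau$-orbits of an arbitrary artin algebra? Our proof depends on the formula $\tau\cong\nu\Omega^2$, which is not available there. Second, is the exceptional set of density zero always finite for algebras over fields of characteristic zero? With more generators $x_i$, the above construction realizes the zero set of any linear recurrence $\sum_i c_i\lambda_i^n$, so a positive answer would contain the Skolem-Mahler-Lech theorem for such recurrences. Third, by Theorem \ref{thm3}, the question of Ramras is now equivalent to asking whether every nearly periodic Betti sequence over a commutative noetherian local ring is eventually constant.

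\bibliographystyle{amsplain}

\begin{thebibliography}{99}

\bibitem{AHS} I. M. Aberbach, A. Hosry and J. Striuli, \textit{Uniform Artin-Rees bounds for syzygies}, Adv. Math. \textbf{285} (2015), 478--496.

\bibitem{AR} M. Auslander and I. Reiten, \textit{Modules determined by their composition factors}, Illinois J. Math. \textbf{29} (1985), 280--301.

\bibitem{ARS} M. Auslander, I. Reiten and S. O. Smal{\o}, \textit{Representation Theory of Artin Algebras}, Cambridge Stud. Adv. Math. \textbf{36} (Cambridge Univ. Press, 1995).

\bibitem{Av} L. L. Avramov, \textit{Infinite free resolutions}, Six Lectures on Commutative Algebra, Progr. Math. \textbf{166} (Birkh\"auser, 1998), 1--118.

\bibitem{BGT} J. P. Bell, D. Ghioca and T. J. Tucker, \textit{The dynamical Mordell-Lang problem for Noetherian spaces}, Funct. Approx. Comment. Math. \textbf{53} (2015), 313--328.

\bibitem{CCWX} L. Chen, Z. Chen, Y. Wen and W. Xia, \textit{Composition factors and finite representation type}, preprint (2026), arXiv:2610.38813.

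\bibitem{CB} W. W. Crawley-Boevey, \textit{On tame algebras and bocses}, Proc. Lond. Math. Soc. (3) \textbf{56} (1988), 451--483.

\bibitem{E} D. Eisenbud, \textit{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. \textbf{260} (1980), 35--64.

\bibitem{GP} V. N. Gasharov and I. V. Peeva, \textit{Boundedness versus periodicity over commutative local rings}, Trans. Amer. Math. Soc. \textbf{320} (1990), 569--580.

\bibitem{GZ} E. L. Green and D. Zacharia, \textit{Auslander-Reiten components containing modules with bounded Betti numbers}, Trans. Amer. Math. Soc. \textbf{361} (2009), 4195--4214.

\bibitem{JMS} A. Jaworska, P. Malicki and A. Skowro\'nski, \textit{Auslander-Reiten components determined by their composition factors}, Proc. Amer. Math. Soc. \textbf{140} (2012), 4131--4140; arXiv:1112.0458.

\bibitem{JL} C. U. Jensen and H. Lenzing, \textit{Model Theoretic Algebra}, Algebra Logic Appl. \textbf{2} (Gordon and Breach, 1989).

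\bibitem{JS} D. A. Jorgensen and L. M. \c{S}ega, \textit{Asymmetric complete resolutions and vanishing of Ext over Gorenstein rings}, Int. Math. Res. Not. (2005), no. 56, 3459--3477.

\bibitem{LZ} B. Le and B. Zhu, \textit{Composition factor algebras and finite representation type}, preprint (2026), arXiv:2610.41527.

\bibitem{Le} C. Lech, \textit{A note on recurring series}, Ark. Mat. \textbf{2} (1953), 417--421.

\bibitem{Les} J. Lescot, \textit{Asymptotic properties of Betti numbers of modules over certain rings}, J. Pure Appl. Algebra \textbf{38} (1985), 287--298.

\bibitem{LS} S. Liu and R. Schulz, \textit{The existence of bounded infinite $D\Tr$-orbits}, Proc. Amer. Math. Soc. \textbf{122} (1994), 1003--1005.

\bibitem{MR} E. Marmolejo and C. M. Ringel, \textit{Modules of bounded length in Auslander-Reiten components}, Arch. Math. (Basel) \textbf{50} (1988), 128--133.

\bibitem{Ma} H. Matsumura, \textit{Commutative Ring Theory}, Cambridge Stud. Adv. Math. \textbf{8} (Cambridge Univ. Press, 1986).

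\bibitem{Ra} M. Ramras, \textit{Sequences of Betti numbers}, J. Algebra \textbf{66} (1980), 193--204.

\bibitem{RSS} I. Reiten, A. Skowro\'nski and S. O. Smal{\o}, \textit{Short chains and short cycles of modules}, Proc. Amer. Math. Soc. \textbf{117} (1993), 343--354.

\bibitem{Ri} C. M. Ringel, \textit{Representation theory of finite-dimensional algebras}, Representations of Algebras (Durham, 1985), London Math. Soc. Lecture Note Ser. \textbf{116} (Cambridge Univ. Press, 1986), 7--79.

\bibitem{Sch} A. H. Schofield, \textit{Bounding the global dimension in terms of the dimension}, Bull. Lond. Math. Soc. \textbf{17} (1985), 393--394.

\bibitem{Se} J.-P. Serre, \textit{Local Fields}, Grad. Texts in Math. \textbf{67} (Springer Verlag, 1979).

\bibitem{Z} Y. Zhang, \textit{The modules in any component of the AR-quiver of a wild hereditary Artin algebra are uniquely determined by their composition factors}, Arch. Math. (Basel) \textbf{53} (1989), 250--251.

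\end{thebibliography}

\end{document}
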